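\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\simq}{\sim_{\Q}}
\newcommand{\dto}{\dashrightarrow}
\newcommand{\tZ}{\tilde Z}
\newcommand{\hX}{\hat X}
\DeclareMathOperator{\ord}{ord}
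\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}

\title{Boundedness of rational maps of bounded dynamical degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every dimension, the first dynamical degree of a dominant rational self-map bounds the complexity of its birational conjugacy class. The maps with $\lambda_1\le\Lambda$ that preserve no fibration form a bounded family up to conjugacy, provided one sets aside those which are \'etale in codimension one on a variety without non-constant regular functions. On the bounded model, the degree of the $n$-th iterate equals $\lambda_1^n$ up to a uniform factor. For endomorphisms of affine varieties nothing has to be set aside, and the bound is polynomial in $\lambda_1$. In particular, a polynomial automorphism in any dimension either preserves a fibration or has purely exponential degree growth, even in the resonant case $\lambda_1^2=\lambda_2$. The geometric core of the proof is a Noether--Fano inequality on a bounded model for nef $b$-divisors.
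\end{abstract}

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Consider a complex projective variety $X$ of dimension $d\ge2$ and a dominant rational map $f\colon X\dto X$. An ample class $\om$ gives rise to degrees $\deg_k(f)=(f^*\om^k\cdot\om^{d-k})$, and to dynamical degrees
\[
\lambda_k(f)=\lim_{n\to\infty}\deg_k(f^n)^{1/n}.
\]
We write $\deg$ for $\deg_1$, and take $\om=\cO(1)$ when $X$ is embedded in a projective space. A birational change of coordinates leaves $\lambda_1(f)$ unchanged, but it can make $\deg(f)$ arbitrarily large. Two questions follow. How far can the sequence $\deg(f^n)$ be from $\lambda_1(f)^n$? And are there coordinates in which $\deg(f)$ is controlled by $\lambda_1(f)$?

The first question is settled when $\lambda_1^2>\lambda_2$. Boucksom, Favre and Jonsson~\cite{BFJ} for surfaces, and Dang and Favre~\cite{DF} in general, proved that $\deg(f^n)\sim c\,\lambda_1^n$ by exhibiting a spectral gap. The resonant case $\lambda_1^2=\lambda_2$ is listed in~\cite{DF} as an open problem. Hu~\cite{Hu} has recently shown that $\deg(f^n)=O(n^{2d-2}\lambda_1^n)$ for all maps. One expects a polynomial factor to have a geometric cause: for birational surface maps~\cite{DiF} and for polynomial maps of the plane~\cite{FJ}, it appears only in the presence of an invariant fibration.

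The second question was answered by Blanc and Cantat~\cite{BC} for plane Cremona transformations with $\lambda_1>1$. Their proof uses the hyperbolic geometry of the Picard--Manin space and Noether's inequality. We are not aware of an analogue in higher dimension, even under the assumption $\lambda_1^2>\lambda_2$.

\bigskip

We address both questions at once. Say that $f$ \emph{preserves a fibration} if $\pi\circ f=h\circ\pi$ for some dominant rational maps $\pi\colon X\dto Z$ and $h\colon Z\dto Z$ with $0<\dim Z<d$. Otherwise $f$ is \emph{primitive}. No condition is put on the iterates of $f$.

Say that $f$ is \emph{pseudo-\'etale} if $X$ is birational to a smooth quasi-projective variety $U$ with $\cO(U)=\C$, in such a way that $f$ induces an \'etale morphism $U'\to U$ on an open set $U'\subset U$ whose complement has codimension at least $2$. Pseudo-automorphisms and isogenies of abelian varieties are the basic examples.

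\begin{thmi}\label{thm:main}
For all $d\ge2$ and $\Lambda\ge1$ there is a constant $C$ with the following property. Let $f$ be a primitive dominant rational self-map of a $d$-dimensional variety, which is not pseudo-\'etale and satisfies $\lambda_1(f)\le\Lambda$. Then $f$ is birationally conjugate to a self-map $g$ of a variety $Y\subset\Pp^N$ of degree at most $C$, such that
\begin{equation}\label{eq:main}
\frac1d\,\lambda_1(f)^n\le\deg(g^n)\le C\,\lambda_1(f)^n\qquad\text{for all } n\ge0.
\end{equation}
\end{thmi}

These maps therefore fit, up to conjugacy, into finitely many algebraic families. The variety is not fixed in advance, and $f$ need not be invertible. The statement is a non-linear counterpart of a classical fact: integer matrices of given size and bounded spectral radius, with irreducible characteristic polynomial, fall into finitely many conjugacy classes.

Neither assumption on $f$ can be dropped. The $n$-th iterate of the skew product $(x^2,xy^2)$ has degree $2^n+n2^{n-1}$. Translations with dense orbits on simple abelian varieties are primitive and have $\lambda_1=1$, but these varieties are not birationally bounded.

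For regular maps of affine varieties the second assumption is not needed, and the dependence on $\lambda_1$ is explicit.

\begin{thmi}\label{thm:affine}
Let $f$ be a primitive dominant endomorphism of an affine variety of dimension $d\ge2$. Then the conclusion of Theorem~\ref{thm:main} holds with $C=C_d\,\lambda_1(f)^{d(d-1)}$, where $C_d$ depends only on $d$.
\end{thmi}

Up to a bounded factor, the degree sequence does not depend on the birational model. We thus get an obstruction to polynomial factors in the resonant case.

\begin{cori}\label{cor:growth}
If the sequence $\deg(f^n)/\lambda_1(f)^n$ is unbounded, then $f$ preserves a fibration or is pseudo-\'etale. If moreover $f$ is an endomorphism of an affine variety, for instance a polynomial automorphism of $\A^d$, then it preserves a fibration.
\end{cori}

On a uniruled variety, part of Theorem~\ref{thm:main} survives for pseudo-\'etale maps.

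\begin{thmi}\label{thm:varieties}
The uniruled varieties of dimension $d\ge2$ that carry a primitive dominant rational self-map with $\lambda_1\le\Lambda$ are birationally bounded.
\end{thmi}

These results suggest two statements that we do not prove.

\begin{conj}
Every primitive map satisfies $\deg(f^n)=O(\lambda_1(f)^n)$.
\end{conj}

\begin{conj}
Theorem~\ref{thm:main} holds for all primitive self-maps of uniruled varieties.
\end{conj}

\bigskip

Here is the plan of the proof. For each $\mu>\lambda_1(f)$, a truncation of the resolvent series of~\cite{DF} gives a nef and big $b$-divisor $M$ with $f^*M\le\mu M$. We rescale it until $K+M$ lies on the boundary of the pseudo-effective cone. This produces rational curves of bounded $M$-degree, and by primitivity their first iterates connect $X$. We then replace $M$, whose denominators are uncontrolled, by an actual linear system. The result is a conjugate of $f$ that lies in a bounded family and has degrees at most $C\mu^n$. As the family is Noetherian, we can let $\mu$ decrease to $\lambda_1(f)$. A similar argument, with compactness in place of Noetherianity, shows that irreducible sets of matrices have extremal norms~\cite{El}.

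In the affine case, $M$ is supported at infinity and can simply be rounded up. In general, we build the linear system from the critical divisors of the iterates of $f$, and we need a bounded model on which these divisors are dominated by $M$. This is Theorem~\ref{thm:NF}, which involves no dynamics. Its proof descends a tower of Mori fibre spaces, as in the work of Birkar, Di Cerbo and Svaldi~\cite{BDS} and of Birkar~\cite{Bi3} on rationally connected Calabi--Yau pairs. In our situation the adjoint divisor is not numerically trivial, and we must also control the singularities of $M$ on the bounded model.

\bigskip

Several questions remain.
\begin{itemize}
\item We say nothing about maps that preserve a fibration. In particular we do not settle Silverman's conjecture~\cite[Conjecture~2]{Si} that the exponent of the polynomial factor is an integer.
\item The constant in Theorem~\ref{thm:main} is not effective. By analogy with~\cite{BC} and Theorem~\ref{thm:affine}, it should be polynomial in $\Lambda$.
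\item We rely on the minimal model program and on Birkar's boundedness theorems, so the method is at present limited to characteristic zero.
\end{itemize}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Divisors and rational curves}

We work over $\C$, and divisors have rational coefficients unless they are called integral.

\subsection{$b$-divisors}

A \emph{model} of $X$ is a normal projective variety with the same function field. By a \emph{$b$-divisor} we always mean a Cartier one, that is, a $\Q$-Cartier divisor on some model, identified with its pull-backs to higher models. For instance, the canonical divisor $K_{X'}$ of a smooth model is a $b$-divisor, and it depends on $X'$. Dominant rational maps act on $b$-divisors by pull-back, functorially.

The trace of $D$ on a model $X'$ is denoted by $D_{X'}$. We write $D\le D'$ if $D'-D$ is effective, and $D\preceq D'$ if $D'-D$ is $\Q$-linearly equivalent to an effective $b$-divisor. If $D$ is nef and $D_{X'}$ is $\Q$-Cartier, then $D\le D_{X'}$ by the negativity lemma. If $D$ is nef and $H$ is nef and big, then Siu's inequality~\cite[Theorem~2.2.15]{La} says that
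\begin{equation}\label{eq:siu}
d\,\frac{(D\cdot H^{d-1})}{(H^d)}\,H-D\quad\text{is pseudo-effective.}
\end{equation}

A \emph{valuation} is a non-negative rational multiple of $\ord_E$, where $E$ is a prime divisor over $X$. This class is stable under restriction to subfields. We write $v(D)$ for the order of a $b$-divisor along $v$, and $A_{X,B}(v)$ for the log discrepancy of a sub-pair, which is homogeneous in $v$. We set $A_X=A_{X,0}$ and $A_{X,B}(E)=A_{X,B}(\ord_E)$.

If $M$ is nef and big on a smooth $X$ and $\gamma>0$, then Kodaira's lemma and Bertini's theorem give an effective $G\simq M$ such that
\begin{equation}\label{eq:bertini}
v(G)\le\gamma\,A_X(v)\quad\text{for all } v.
\end{equation}

A collection of projective varieties, possibly endowed with divisors, ideals or maps, is \emph{bounded} if it is parametrized by a scheme of finite type. By Noetherian induction, the members of a bounded collection admit log resolutions that again form a bounded collection. We use such uniformity statements freely.

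\subsection{Covering families}

A \emph{covering family} on $X$ is a dominant rational map $\Gamma\colon\Pp^1\times T\dto X$, with $T$ irreducible, that is non-constant on a general $\Pp^1\times\{t\}$. Let $(D\cdot\Gamma)$ be the degree of a $b$-divisor $D$ on a general member. It is non-negative if $D$ is pseudo-effective. For a dominant self-map $f$, the composition $f\Gamma$ is a covering family and $(D\cdot f\Gamma)=(f^*D\cdot\Gamma)$. A general member is a free curve on any smooth model $X'$, so
\begin{equation}\label{eq:free}
(K_{X'}\cdot\Gamma)\le-2.
\end{equation}

We say that a smooth model $X'$ \emph{resolves} $\Gamma$ if every closed subset of codimension $\ge2$ in $X'$ is avoided by a general member. In that case $(D\cdot\Gamma)=(D_{X'}\cdot\Gamma)$ for all $D$. The deformations of a free curve on $X'$ form a covering family resolved by $X'$, see~\cite[II.3.7]{Ko96}.

Any given $\Gamma$ is resolved by all sufficiently high smooth models. Indeed, the integer $(K_{X'}\cdot\Gamma)$ is non-decreasing in $X'$ and bounded by~\eqref{eq:free}, and it increases when we blow up a subset of codimension $\ge2$ met by the general member.

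\begin{defi}
A finite set $\cG$ of covering families is \emph{separating} if no non-constant rational function is constant on the general member of every $\Gamma\in\cG$.
\end{defi}

The next lemma is a form of the gluing argument of Koll\'ar, Miyaoka and Mori~\cite{KMM}.

\begin{lem}\label{lem:volume}
Let $\cG$ be a separating set on $X$. Then $X$ is rationally connected. If $D$ and $H$ are nef $b$-divisors of degree at most $a$ and $b$ respectively on all $\Gamma\in\cG$, then
\[
(D\cdot H^{d-1})\le2^{d(d+1)}\,a\,b^{d-1}.
\]
\end{lem}

\begin{proof}
We may assume $a,b>0$. Put $N=D/a+H/b$, and suppose that $N$ is determined on the smooth model $X$. For a component $\cM$ of the space of non-constant free morphisms $\phi\colon\Pp^1\to X$, let $R(\cM)\subset X\times X$ be the closure of the set of pairs $(\phi(0),\phi(\infty))$. It is irreducible and symmetric, of dimension $>d$.

A point of $\cM\times_X\cM'$ is a chain of two free curves. Such a chain is smoothable, and it is a smooth point of the space of stable maps. Each component of $\cM\times_X\cM'$ thus determines a component $\cM''$, whose $N$-degree is the sum of those of $\cM$ and $\cM'$. The variety $R(\cM'')$ contains every pair of points lying on one of these chains. As the evaluation maps are smooth, it contains $R(\cM)$ and $R(\cM')$.

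Let $\cM_1,\cM_2,\dots$ be the components that contain the members of $\cG$. Start with $\cM=\cM_1$, and glue $\cM$ with itself or with some $\cM_i$ whenever this enlarges $R=R(\cM)$. The process stops after fewer than $d$ steps, with $N$-degree at most $2^{d+1}$. At that point $R$ contains every $R(\cM_i)$, and its fibres satisfy $R_y\subset R_x$ for general $(x,y)\in R$. By symmetry $R_x=R_y$. The rational map $x\mapsto R_x$ to the Chow variety is then constant on the general member of each $\Gamma\in\cG$. So it is constant, and $R=X\times X$.

Two general points are therefore joined by a rational curve of $N$-degree at most $2^{d+1}$. This bounds by $2^{d+1}$ the multiplicity at a general point of any effective divisor $\Q$-linearly equivalent to $N$. Hence $(N^d)\le2^{d(d+1)}$, and we conclude by expanding $(N^d)$.
\end{proof}

\subsection{Results from birational geometry}

A pair is $\eps$-lc if all prime divisors over it have log discrepancy $\ge\eps$. We use three theorems of Birkar, valid over any algebraically closed field of characteristic zero.

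\begin{thm}\label{thm:birkar}
Given $d$ and $\eps>0$, there are rational numbers $\tau,\delta\in(0,1)$ and an integer $m$ such that the following holds in dimension $\le d$.
\begin{enumerate}
\item \emph{\cite[Theorems~1.1 and~1.8]{Bi1}} The $\eps$-lc Fano varieties $F$ are bounded. If $\Delta$ and $G$ are effective divisors $\Q$-linearly equivalent to $-K_F$, and $(F,\Delta)$ is $\eps$-lc, then $\tau\,v(G)\le A_{F,\Delta}(v)$ for all $v$.
\item \emph{\cite[Theorem~1.1]{Bi2}} If $Y$ is projective and $\eps$-lc, and $N$ is a nef and big integral divisor with $N-K_Y$ pseudo-effective, then $|mN|$ defines a birational map.
\item \emph{\cite[Theorem~1.1]{Bi3}} Let $(Y,\Delta)$ be an $\eps$-lc pair and $Y\to Z$ a contraction, with $K_Y+\Delta\simq0$ over $Z$ and $-K_Y$ big over $Z$. Then $A_{Y,\Delta}(v)\ge\delta$ whenever $v$ restricts to $\ord_w$ for a prime divisor $w$ over $Z$.
\end{enumerate}
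\end{thm}

We also need the canonical bundle formula for generalized pairs.

\begin{thm}[{\cite[Theorem~1.4]{Fi}}]\label{thm:cbf}
Let $\pi\colon Y\to Z$ be a contraction of normal projective varieties, with $Y$ $\Q$-factorial. Let $B$ be a divisor on $Y$ and $M$ a nef $b$-divisor such that $K_Y+B+M_Y\simq\pi^*\Omega$. Put
\[
\alpha(v)=A_{Y,B}(v)-v(M_Y-M).
\]
Suppose that $B$ is effective on the generic fibre, and that $\alpha(v)\ge0$ whenever $v$ is trivial on $\C(Z)$. For a non-trivial valuation $w$ of $\C(Z)$, let $\alpha_Z(w)$ be the minimum of $\alpha$ over the extensions of $w$.

Then there is a nef $b$-divisor $M_Z$ over $Z$ such that, on every sufficiently high smooth model $\tZ$,
\[
\Omega\simq K_{\tZ}+\Delta+M_Z\quad\text{and}\quad\alpha_Z=A_{\tZ,\Delta},\qquad\text{where }\Delta=\sum_{w\subset\tZ}(1-\alpha_Z(w))\,w.
\]
\end{thm}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

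\section{Adjoint divisors}

\begin{defi}
An \emph{$\eps$-triple} $(X,B,M)$ consists of a smooth projective variety $X$, a divisor $B$ with simple normal crossing support and coefficients in $[0,1-\eps]$, and a nef and big divisor $M$, such that $K_X+B+M$ is pseudo-effective.
\end{defi}

For such a triple we have $A_{X,B}\ge\eps A_X$. We set
\[
B^+=\sum_E\max\{0,1-A_{X,B}(E)\}\,E,
\]
where $E$ runs over all prime divisors over $X$. The sum is finite. If $\hX$ is a log resolution of $(X,B)$, then the part of $B^+$ lying on $\hX$ defines an $\eps$-triple $(\hX,B^+,M)$.

\subsection{Rounding}

\begin{lem}\label{lem:round}
There is an integer $m=m(d,\eps)$ with the following property. If $(X,B,M)$ is an $\eps$-triple of dimension $d$, and $P$ is an integral divisor on $X$ with $K_X+B+2M\preceq P$, then $|mP|$ defines a birational map.
\end{lem}

\begin{proof}
Write $P\simq K_X+B+2M+G$ with $G\ge0$. We pass to a log resolution, replace $B$ by $B^+$, and add an effective integral exceptional divisor to $P$. This does not change the sections of $mP$, so we may assume that $B+G$ has simple normal crossing support.

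Let $q=\lceil2/\eps\rceil$ and $N=P-\frac1q\lfloor qG\rfloor$. Then $qN$ is integral, and $N\simq K_X+B'+2M$, where $B'\ge B$ has coefficients $\le1-\eps/2$. In particular $N$ is big. By~\eqref{eq:bertini} and~\cite{BCHM}, it has an $\eps/4$-lc minimal model $Y$. The integral divisor $qN_Y$ is nef and big, and $qN_Y-K_Y$ is big. By Theorem~\ref{thm:birkar}~(2), a bounded multiple of $qN_Y$ defines a birational map. The same multiple of $qN$ has the same sections, and $N\le P$.
\end{proof}

\subsection{The pseudo-effective threshold}

\begin{lem}\label{lem:mori}
Let $(X,B,M)$ be an $\eps$-triple of dimension $d$ such that $K_X+B+M$ is not big. There are a birational contraction $X\dto X'$ onto a $\Q$-factorial variety, a Mori fibre space $\pi\colon X'\to Z$, and a semiample divisor $\Omega$ on $Z$, such that
\[
K_{X'}+B_{X'}+M_{X'}\simq\pi^*\Omega\quad\text{and}\quad K_X+B+M\simq\pi^*\Omega+N,
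\]
where the $b$-divisor $N$ is effective and exceptional over $X'$.

Let $F$ be the generic fibre of $\pi$, and put $\alpha(v)=A_{X,B}(v)+v(N)$. The following holds for constants $\tau\in(0,1)$ and $C$ that depend only on $d$ and $\eps$.
\begin{enumerate}
\item The general fibres of $\pi$ are $\eps$-lc Fano varieties.
\item If $G\simq-K_F$ is effective and $v$ is trivial on $\C(Z)$, then $\tau\,v(G)\le\alpha(v)$.
\item There is a covering family $\Gamma$, resolved by $X$, with $((B+M)\cdot\Gamma)\le C$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $G_0\simq M$ as in~\eqref{eq:bertini} with $\gamma=\eps/2$. By~\cite{BCHM}, the klt pair $(X,B+G_0)$ has a good minimal model. The associated fibration has fibres of positive dimension, on which the canonical class is not pseudo-effective because $G_0$ is big. A $K$-MMP over its base thus ends with a Mori fibre space $X'\to Z$. This second program is crepant for $K+B+G_0$, which gives the first assertions.

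We have $\alpha(v)=A_{X',B_{X'}}(v)-v(M_{X'}-M)$. Hence $A_{X'}\ge\alpha\ge\eps A_X$, which proves~(1). The pair $(X',(B+G_0)_{X'})$ has log discrepancy $\alpha(v)-v(G_0)\ge\alpha(v)/2$, so (2) follows from Theorem~\ref{thm:birkar}~(1).

The geometric generic fibre is uniruled and lies in a bounded family. It thus has a resolution carrying a free rational curve on which $-K_F$ and $\sum A_F(E)E$ have bounded degree, the sum being over the exceptional divisors. Deforming this curve and spreading it out gives a covering family $\Gamma$ on $X$. We have $M\le M_{X'}$, and $\ord_E(B)\le A_X(E)\le\eps^{-1}A_F(E)$. Therefore
\[
((B+M)\cdot\Gamma)\le(-K_F\cdot\Gamma)+\eps^{-1}\sum A_F(E)\,(E\cdot\Gamma)\le C.
\]
To get (3), replace $\Gamma$ by the family of its deformations on $X$.
\end{proof}

\begin{rem}
The first paragraph of the proof works with real coefficients. Intersecting with a curve in a fibre of $\pi$ then shows that the pseudo-effective thresholds used below are rational.
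\end{rem}

\subsection{Descent to the base}

In the situation of Lemma~\ref{lem:mori}, Theorem~\ref{thm:cbf} applies to $\pi$ and defines $\alpha_Z$ and $M_Z$.

\begin{lem}\label{lem:base}
The $b$-divisor $M_Z$ is nef and big, and $\alpha_Z(w)\ge\delta=\delta(d,\eps)$ for every prime divisor $w$ over $Z$.

Moreover, let $u\in\C(X)^*\otimes\Q$ be such that the trace of $B+M+\dv u$ on $F$ is effective. Then there is a $b$-divisor $T\simq2M_Z$ such that
\begin{equation}\label{eq:key}
w(T)\ge\tau\,v(M+\dv u)-\big(\alpha(v)-\alpha_Z(w)\big)
\end{equation}
for every valuation $v$ whose restriction $w$ to $\C(Z)$ is non-trivial.
\end{lem}

\begin{proof}
The lower bound on $\alpha_Z$ is Theorem~\ref{thm:birkar}~(3) applied to $(X',(B+G_0)_{X'})$.

Given $u$, consider on $X'$ the boundary $B_{X'}+\tau(M_{X'}+\dv u)$ and the nef part $(1-\tau)M$. This boundary is effective on $F$, and the associated function is
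\[
\alpha^u(v)=\alpha(v)-\tau\,v(M+\dv u).
\]
If $v$ is trivial on $\C(Z)$, then $v(M+\dv u)\le v(B_{X'}+M_{X'}+\dv u)$, so $\alpha^u(v)\ge0$ by Lemma~\ref{lem:mori}~(2). Theorem~\ref{thm:cbf} yields a nef $b$-divisor $M_Z^u$. The formula $w(T^u)=\alpha_Z(w)-\alpha^u_Z(w)$ then defines a $b$-divisor $T^u\simq M_Z-M_Z^u$. It satisfies~\eqref{eq:key}, since $\alpha^u_Z(w)\le\alpha^u(v)$.

As $M$ is big, there is a choice of $u$ for which $M+\dv u\ge\pi^*H$, with $H$ a small effective ample divisor on $Z$. Apply~\eqref{eq:key} with $v$ computing $\alpha_Z(w)$. We get $T^u\ge\tau H$, so $M_Z$ is big.

For an arbitrary $u$, we obtain $T$ by adding to $T^u$ an effective $b$-divisor $\Q$-linearly equivalent to $M_Z^u+M_Z$, which is big.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Towers of Mori fibre spaces}

The Mori fibre spaces of a tower live on different models. Instead of gluing them into one variety, we only keep track of which prime divisors are present.

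\subsection{Frames}

A \emph{frame} of $X$ is a set $\cW$ of prime divisors over $X$ that differs by finitely many elements from the set of prime divisors of $X$. A divisor on $\cW$ is a finite $\Q$-linear combination of its elements. Any $b$-divisor has a trace on $\cW$, and so does $B^+$. We denote these traces by the same letters. A rational form of top degree defines an integral divisor $K_\cW$. The relations $\simq$, $\le$ and $\preceq$ make sense on $\cW$.

\begin{prop}\label{prop:tower}
Given $d,\eps,a$, there is a constant $C$ with the following property. Let $(X,B,M)$ be an $\eps$-triple of dimension $d$, and $\cG$ a separating set such that $((K_X+B+M)\cdot\Gamma)\le a$ for all $\Gamma\in\cG$. Then one can find
\begin{itemize}
\item a frame $\cW$ and an integral divisor $Q$ on $\cW$,
\item an effective divisor $D\simq K_X+B+M$ on $X$,
\item fields $\C(X)=\KK_0\supsetneq\dots\supsetneq\KK_r=\C$, and for each $j<r$ a rational map $\phi_j$ from $X$ to a projective space whose image has function field $\KK_j$,
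\end{itemize}
such that the following holds, with $H_j=\phi_j^*\cO(1)$.
\begin{enumerate}
\item[(i)] On $\cW$, each of $K_\cW$, $B^+$, $M$ and $H_j$ is $\preceq Q$.
\item[(ii)] There is a dense open subset of $X$ on which every effective divisor $G\simq Q$ on $\cW$ has multiplicity $\le C$ at all points.
\item[(iii)] Let $T$ be the pull-back by $\phi_j$ of a hypersurface of degree $e$ not containing the image. If $v$ is trivial on $\KK_{j+1}$, then
\[
v(T)\le Ce\,\big(A_{X,B}(v)+v(D)\big).
\]
\end{enumerate}
\end{prop}

The proof occupies the rest of this section. We argue by induction on $d$, the case $d=0$ being empty. The letter $C$ denotes various constants that depend only on $d,\eps,a$.

\subsection{A triple on the base}

Replacing each $\Gamma\in\cG$ by the family of its deformations on $X$, we may assume that $X$ resolves all members of $\cG$. Let $t\le1$ be the smallest number such that $K_X+t(B+M)$ is pseudo-effective. Intersecting with a member of $\cG$ and using~\eqref{eq:free}, we get $0\le ta-2(1-t)$. Thus
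\begin{equation}\label{eq:t}
t\ge2/(a+2).
\end{equation}
Apply Lemmas~\ref{lem:mori} and~\ref{lem:base} to the triple $(X,tB,tM)$, and keep their notation.

Choose a smooth model $\tZ\to Z$ as in Theorem~\ref{thm:cbf} with the following properties. It resolves the images $\pi\Gamma$, $\Gamma\in\cG$, whose general member is non-constant. The union of the support of $\Delta$ and of the exceptional locus has simple normal crossings. The components of $\Delta$ with positive coefficient are disjoint, which can be arranged by~\cite[Proposition~2.36]{KM}. The last condition gives
\begin{equation}\label{eq:terminal}
\alpha_Z(w)\ge1+\delta\quad\text{for every prime divisor $w$ exceptional over $\tZ$.}
\end{equation}
Let $\hX$ be a smooth model that dominates $X$ and $X'$, maps to $\tZ$, and contains a divisor computing $\alpha_Z(w)$ for each prime $w\subset\tZ$.

Let $E$ be a prime divisor over $X$ such that $\ord_E$ restricts to $b\ord_w$ on $\C(Z)$, with $b\ge1$. Set
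\[
\nu(E)=\frac{\alpha(E)-1+tB^+(E)}{b},\qquad\theta(E)=1-\alpha_Z(w)+\nu(E).
\]
Since $\alpha\ge A_{X,tB}=tA_{X,B}+(1-t)A_X$, the numerator of $\nu(E)$ is non-negative. We also have
\begin{equation}\label{eq:theta}
\theta(E)=\Big(\frac{\alpha(E)}b-\alpha_Z(w)\Big)+\Big(1-\frac1b\Big)+\frac{tB^+(E)}b,
\end{equation}
a sum of three non-negative terms. If $E$ computes $\alpha_Z(w)$, then $\theta(E)\le1$.

We now select one divisor $E_w$ above each prime divisor $w$ over $Z$. If $w\subset\tZ$, we take a divisor of $\hX$ dominating $w$ on which $\nu$ is minimal. Otherwise we take a divisor computing $\alpha_Z(w)$. Let $b_w$ be its multiplicity and put $\theta(w)=\theta(E_w)$. Then
\[
\max\{0,1-\alpha_Z(w)\}\le\theta(w)\le1.
\]
The numbers $\theta(w)$ play the role of the coefficients in the formula of Fujino and Mori~\cite{FM}. To keep them away from $1$, we define
\[
B_Z=\frac12\sum_{w\subset\tZ}\big(\theta(w)+\max\{0,1-\alpha_Z(w)\}\big)\,w,\qquad E_Z=B_Z-\Delta.
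\]
The coefficients of $B_Z$ lie in $[0,1-\delta/2]$, and the coefficient of $w$ in $E_Z$ lies in $[0,\nu(E_w)]$. Every prime divisor of $Z$ is dominated by a prime divisor of $X'$, on which $\nu$ vanishes. So $E_Z$ is exceptional over $Z$. It follows that $(\tZ,B_Z,M_Z)$ is a $\delta/2$-triple, with
\[
K_{\tZ}+B_Z+M_Z\simq\Omega+E_Z.
\]

The non-constant families $\pi\Gamma$ form a separating set on $Z$. Let us bound their degrees. The effective divisor $\sum_{E\subset\hX}(\alpha(E)-1+tB^+(E))E$ has the same trace on $X$ as $N$. It dominates $\pi^*E_Z$, except along divisors that map to a subset of codimension $\ge2$ in $\tZ$. As $X$ resolves $\Gamma$ and $\tZ$ resolves $\pi\Gamma$, we get
\[
((\Omega+E_Z)\cdot\pi\Gamma)\le((\pi^*\Omega+N)\cdot\Gamma)\le a.
\]
The induction hypothesis thus applies to $(\tZ,B_Z,M_Z)$. It provides $\cW_Z$, $Q_Z$ and $D_Z$, as well as the fields $\KK_1=\C(Z),\dots,\KK_r$ and the maps $\phi_1,\dots,\phi_{r-1}$.

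\subsection{The frame}

Let $\cW$ consist of the prime divisors of $X'$ that dominate $Z$, called horizontal, and of the $E_w$ for $w\in\cW_Z$. This is a frame, because for all but finitely many $w$ the divisor $E_w$ is the unique divisor of $X'$ dominating $w$. Setting $\pi^*w=b_wE_w$ defines a pull-back from $\cW_Z$ to $\cW$, compatible with traces and with $\simq$.

On $\cW_Z$, put $\Theta=\sum\theta(w)w$ and $\Delta=\sum(1-\alpha_Z(w))w$. Write $\Delta=\Delta_+-\Delta_-$ for the decomposition into positive and negative parts. We have $K_{\cW_Z}+\Delta+M_Z\simq\Omega\succeq0$ and $\Delta_+\le B_Z^+$. Property (i) for $Z$ therefore gives
\[
-K_{\cW_Z}\preceq2Q_Z\quad\text{and}\quad\Delta_-\preceq3Q_Z.
\]
By~\eqref{eq:terminal}, we obtain
\begin{equation}\label{eq:Theta}
\Theta\le2B_Z^++\delta^{-1}\Delta_-\preceq C\,Q_Z.
\end{equation}

The definition of $\alpha$ shows that $K_\cW+tB^++tM\simq\pi^*\Omega+\sum b_w\nu(E_w)E_w$. In other words,
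\[
K_\cW+tB^++tM\simq\pi^*(K_{\cW_Z}+M_Z+\Theta).
\]
Let $R$ be the sum of $tM$ and of the horizontal part of $tB^+$, so that $R\succeq0$. By~\eqref{eq:theta}, the rest of $tB^+$ is the pull-back of a divisor lying between $0$ and $\Theta$. Hence $-K_\cW\simq R+\pi^*\Xi$ with $\pm\Xi\preceq C\,Q_Z$. For a suitable bounded integer $c$, the integral divisor $Q_0=-K_\cW+c\,\pi^*Q_Z$ then satisfies
\begin{equation}\label{eq:Q0}
R+\pi^*Q_Z\preceq Q_0\preceq C\,(R+\pi^*Q_Z).
\end{equation}
By~\eqref{eq:t} and~\eqref{eq:Theta}, there is a bounded multiple $Q_1$ of $Q_0$ such that $K_\cW$, $B^+$ and $M$ are all $\preceq Q_1$.

Take a log resolution $X''$ of $(X,B)$ that contains all elements of $\cW$. Extend $4Q_1$ to an integral divisor $P$ on $X''$ by giving large coefficients to the finitely many prime divisors outside $\cW$. Then $K_{X''}+B^++2M\preceq P$, so $|mP|$ defines a birational map $\phi_0$ by Lemma~\ref{lem:round}. We put $Q=4mQ_1$. On $\cW$ we have $H_0\preceq Q$, and $H_j\preceq\pi^*Q_Z\preceq Q$ for $j\ge1$. This proves~(i).

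\subsection{Multiplicities}

By~\eqref{eq:Q0}, it is enough to prove (ii) for an effective divisor of the form
\[
G=R+\pi^*Q_Z+\dv u,\qquad u\in\C(X)^*\otimes\Q.
\]
In this subsection, general points are taken in open sets that do not depend on $G$.

Lemma~\ref{lem:base} applies to $u$ and gives $T\simq2M_Z$, which is determined on $\tZ$. Use~\eqref{eq:key} with $v=\ord_{E_w}/b_w$. Then $v(tM+\dv u)\ge-w(Q_Z)$, and $\alpha(v)-\alpha_Z(w)\le\theta(w)$ by~\eqref{eq:theta}. So $T+\tau Q_Z+\Theta$ is effective on $\cW_Z$. It is $\preceq CQ_Z$, and by induction we get $\mult_z T\le C$ at a general point $z\in Z$.

Now use~\eqref{eq:key} with $v$ the order of vanishing along the fibre $F_z$, and $w=\ord_z$. In this case $\alpha(v)=\alpha_Z(w)=\dim Z$. The order $k$ of $G$ along $F_z$ therefore satisfies $\tau k\le\mult_zT\le C$. If $Z$ is a point, we put $k=0$.

Finally, let $x$ be a general point of $X'$, and $z=\pi(x)$. Choose $n$ such that $nR$ is integral and $u^n\in\C(X)^*$. Near the smooth locus of $F_z$, the divisor $nG$ is cut out by a section of $\cO(nR)$. Expand this section in local coordinates on $Z$ centred at $z$. The coefficients of the terms of lowest order $nk$ are sections of $\cO(nR)|_{F_z}$, and one of them, say $s$, is non-zero. We have $\mult_x(nG)\le nk+\mult_xs$. Since $R|_{F_z}\simq-K_{F_z}$ and $F_z$ is a bounded Fano variety, $\mult_xs\le Cn$. This proves~(ii).

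\subsection{The divisor $D$}

The divisor $D_Z-E_Z\simq\Omega$ is the pull-back of its trace on $Z$, so it is effective. Choose an effective $G\simq M$, and set
\[
D=N+\pi^*(D_Z-E_Z)+(1-t)(B+G).
\]
This $b$-divisor is effective and $\Q$-linearly equivalent to $K_X+B+M$, so it is determined on $X$. For any valuation $v$, with restriction $w$ to $\C(Z)$, we have
\begin{equation}\label{eq:D}
A_{X,B}(v)+v(D)\ge\alpha(v)+w(D_Z-E_Z)\ge A_{\tZ,B_Z}(w)+w(D_Z).
\end{equation}
Hence (iii) holds for $j\ge1$ by induction.

For $j=0$, the $b$-divisor $T\sim eH_0$ is nef, so $T\le T_{X'}$. As $\pi$ has relative Picard number one, we have $T_{X'}|_F\simq-c'K_F$ for some $c'$, and $c'\le Ce$ by (i) and~\eqref{eq:Q0}. If $v$ is trivial on $\C(Z)$, then Lemma~\ref{lem:mori}~(2) gives $v(T)\le Ce\,\alpha(v)$, and we conclude by~\eqref{eq:D}. This completes the proof of Proposition~\ref{prop:tower}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

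\section{A Noether--Fano inequality on a bounded model}

\begin{thm}\label{thm:NF}
Given $d$ and $a$, there is a constant $C$ with the following property. Let $M$ be a nef and big divisor on a smooth projective variety $X$ of dimension $d$. Suppose that $K_X+M$ is pseudo-effective, and that $M$ has degree $\le a$ on all members of a separating set. Then $X$ has a smooth model $W$ with a very ample divisor $H$ such that $((H+M)^d)\le C$ and
\begin{equation}\label{eq:NF}
K_{\hX/W}\preceq3\,(K_{\hX}+M)
\end{equation}
for every smooth model $\hX$ dominating $X$ and $W$. In particular,
\begin{equation}\label{eq:NFcurves}
(-K_W\cdot\Gamma)\le3\,(M\cdot\Gamma)\quad\text{for every covering family }\Gamma.
\end{equation}
\end{thm}

Note that~\eqref{eq:NF} reads $-K_W\preceq2K_{\hX}+3M$, so that~\eqref{eq:NFcurves} follows from~\eqref{eq:free}. In this section, ``bounded'' means bounded in terms of $d$ and $a$.

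\subsection{A first model}

Apply Proposition~\ref{prop:tower} to the triple $(X,0,M)$. By (i) and (ii), the nef $b$-divisor $M+\sum H_j$ has bounded volume. We may assume that the image of each $\phi_j$ is not contained in a hyperplane. The image of $(\phi_0,\dots,\phi_{r-1})$ then has bounded degree in a product of projective spaces of bounded dimensions. Let $V$ be a bounded resolution of this image. The maps $\phi_j$ are morphisms on $V$, and $M$ has bounded degree on $V$.

Choose $G\simq M$ as in~\eqref{eq:bertini} with $\gamma=1/10$, and put
\[
\beta(v)=A_X(v)+v(D)-v(G).
\]
Then
\begin{equation}\label{eq:beta}
\tfrac9{10}\big(A_X(v)+v(D)\big)\le\beta(v)\le A_X(v)+v(D).
\end{equation}
Since $K_X+G-D\simq0$, we can compute $\beta$ on $V$:
\[
\beta(v)=A_V(v)-v(\Delta_1)+v(\Delta_2).
\]
Here $\Delta_1$ and $\Delta_2$ are the traces on $V$ of $G$ and of $K_{\hX/X}+D$, for any smooth $\hX$ dominating $X$ and $V$. They are effective, with $\Delta_1\simq M_V$ and $\Delta_2\simq K_V+M_V$. So they have bounded degree.

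Their supports need not be bounded, so we approximate them by multiplier ideals, see~\cite[Chapter~9]{La}. The definition of these ideals and their subadditivity give
\[
k\,v(\Delta_i)-A_V(v)\le v(\cJ(k\Delta_i))\le k\,v(\Delta_i).
\]
For each fixed $k$, the ideals $\cJ(k\Delta_i)$ are bounded, by Nadel vanishing and Castelnuovo--Mumford regularity. Set
\[
\beta_k(v)=A_V(v)-\tfrac1k\,v(\cJ(k\Delta_1))+\tfrac1k\,v(\cJ(k\Delta_2)),
\]
so that $|\beta_k-\beta|\le A_V/k$. The next lemma shows that this error is small compared with $\beta$.

\subsection{A uniform lower bound for log discrepancies}

\begin{lem}\label{lem:margin}
There is a constant $c=c(d,a)>0$ such that $\beta\ge c\,A_V$.
\end{lem}

\begin{proof}
Suppose that a non-trivial valuation $v_0$ satisfies $\beta(v_0)\le cA_V(v_0)$, with $c$ small. For $j=0,\dots,r-1$, we construct the pull-back $T_j$ by $\phi_j$ of a hypersurface of degree at most $e_j$, such that
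\[
v_0(T_j)\ge A_V(v_0).
\]
The integers $e_j$, and the conditions imposed on $c$, depend only on $d$ and $a$.

If $c\le1/4$, then $\beta_4(v_0)\le A_V(v_0)/2$, so that $v_0(\cJ(4\Delta_1))\ge A_V(v_0)$. The ideal $\cJ(4\Delta_1)$ is bounded and $\phi_0$ is birational. So this ideal contains the ideal of the pull-back $T_0$ of a hypersurface of bounded degree.

Suppose that $T_{j-1}$ has been constructed, with $1\le j\le r$. By (iii) and~\eqref{eq:beta}, there is $\kappa=\kappa(d,a)>0$ such that $\beta(v)\ge\kappa\,v(T_{j-1})$ whenever $v$ is trivial on $\KK_j$. Let $k=\lceil8/\kappa\rceil$, assume $c\le\kappa/4$, and put
\[
\Psi(v)=\beta_k(v)+\tfrac1kA_V(v)-\kappa\,v(T_{j-1}).
\]
Then $\Psi(v)\ge0$ whenever $v$ is trivial on $\KK_j$, whereas $\Psi(v_0)\le-\frac\kappa2A_V(v_0)$. For $j=r$ this is a contradiction, since $\KK_r=\C$.

Let $j<r$. On a bounded log resolution of $T_{j-1}$ and of the two ideals, $(1+\frac1k)^{-1}\Psi$ is the log discrepancy function of a simple normal crossing divisor with bounded coefficients. A component with coefficient $>1$ is non-trivial on $\KK_j$, so it does not dominate $\phi_j(V)$. Hence there is a hypersurface of bounded degree whose pull-back $T$ satisfies $\Psi(v)+v(T)\ge0$ on all components. The same inequality then holds for all valuations. We get $v_0(T)\ge\frac\kappa2A_V(v_0)$, and we take $T_j=\lceil2/\kappa\rceil\,T$.
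\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:NF}]
Let $k=\lceil10/c\rceil$, so that $\frac9{10}\beta\le\beta_k\le\frac{11}{10}\beta$. Let $W\to V$ be a bounded log resolution of $\cJ(k\Delta_1)$ and $\cJ(k\Delta_2)$, and $H$ a very ample divisor of bounded degree on $W$. By~\eqref{eq:siu}, the volume of $H+M$ is bounded.

We have $\beta_k=A_{W,\Delta'}$ for a divisor $\Delta'$ with simple normal crossing support. By~\eqref{eq:beta}, $\beta_k(E)\ge0.81$ for every prime divisor $E$. So the coefficients of $\Delta'$ are at most $0.19$, and $\beta_k\ge0.81A_W$. Therefore
\[
A_X(v)+v(D)\ge\beta(v)\ge\tfrac23A_W(v)\quad\text{for all }v.
\]
If $E$ is exceptional over $W$, then $A_W(E)\ge2$, and we obtain
\[
A_X(E)-1+\ord_E(D)\ge\tfrac23A_W(E)-1\ge\tfrac13\big(A_W(E)-1\big).
\]
This means that $K_{\hX/W}\le3(K_{\hX/X}+D)\simq3(K_{\hX}+M)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

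\section{A criterion for boundedness}

From now on $f\colon X\dto X$ is a primitive dominant rational map, $d\ge2$, and $\lambda=\lambda_1(f)$.

\subsection{Consequences of primitivity}

For a non-constant rational function $u$, let $(u)_\infty$ be the nef $b$-divisor obtained by pulling back the point $\infty\in\Pp^1$. We set
\[
\om_u=\sum_{j=0}^{d-1}f^{j*}(u)_\infty.
\]

\begin{lem}\label{lem:primitive}
\begin{enumerate}
\item The $b$-divisor $\om_u$ is integral, nef and big.
\item For any covering family $\Gamma$, the set $\{\Gamma,f\Gamma,\dots,f^{d-1}\Gamma\}$ is separating.
\item A finite-dimensional $f^*$-stable space of rational $m$-canonical forms has dimension at most $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Primitivity means that every $f^*$-stable field between $\C$ and $\C(X)$ has transcendence degree $0$ or $d$.

(1) Let $j$ be the first index such that $u\circ f^j$ is algebraic over $\C(u,\dots,u\circ f^{j-1})$. The algebraic closure of this field in $\C(X)$ is stable, so $j=d$. Thus $\om_u$ is the pull-back of an ample divisor by a dominant map to $(\Pp^1)^d$.

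(2) Let $\mathbb L_j$ be the field of functions that are constant on the general members of $\Gamma,\dots,f^j\Gamma$. These fields decrease, they are algebraically closed in $\C(X)$, and $\mathbb L_0\ne\C(X)$. If $\mathbb L_j=\mathbb L_{j+1}$, then $\mathbb L_j$ is stable, hence equal to $\C$. Otherwise the transcendence degree drops. So $\mathbb L_{d-1}=\C$.

(3) A larger space would contain a stable plane. The ratio of two forms spanning this plane would generate a stable field of transcendence degree $1$.
\end{proof}

\subsection{Adapted polarizations}

\begin{lem}\label{lem:adapted}
Let $\om$ be a nef and big $b$-divisor and $\mu>\lambda$ a rational number. For $\ell$ large enough, $L=\sum_{j=0}^{\ell-1}\mu^{-j}f^{j*}\om$ is nef and big, and $f^*L\preceq\mu L$.
\end{lem}

\begin{proof}
We have $\mu L-f^*L=\mu(\om-\mu^{-\ell}f^{\ell*}\om)$, which is big for large $\ell$ by~\eqref{eq:siu}.
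\end{proof}

\subsection{Passing to the limit}

\begin{prop}\label{prop:criterion}
Let $b\ge1$. Suppose that for every rational $\mu\in(\lambda,2\lambda)$ there are a covering family $\Gamma$ and a birational map $\phi$ from $X$ onto a subvariety of a projective space, such that $H=\phi^*\cO(1)$ satisfies
\begin{equation}\label{eq:criterion}
(f^{n*}H\cdot\Gamma)\le b\,\mu^n\quad\text{for all }n\ge0.
\end{equation}
Then the conclusion of Theorem~\ref{thm:main} holds with $C=2^{d(d+1)}b^d(2\lambda)^{d(d-1)}$.
\end{prop}

\begin{proof}
Lemmas~\ref{lem:volume} and~\ref{lem:primitive}~(2) give $(f^{n*}H\cdot H^{d-1})\le C\mu^n$ for all $n\ge0$. Choose a sequence $\mu_i\to\lambda$. We obtain conjugates $g_i\colon Y_i\dto Y_i$ of $f$ such that $\deg Y_i\le C$ and $\deg(g_i^n)\le C\mu_i^n$. Each $Y_i$ spans a projective space of dimension at most $C+d$. By~\eqref{eq:siu}, the graph of $g_i$ has bounded degree. So the pairs $(Y_i,g_i)$ correspond to points $t_i$ of a parameter space of finite type.

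Let $T$ be a closed subset of this space which is minimal among those containing $t_i$ for infinitely many $i$, and discard the other indices. Then $T$ is irreducible, and every dense open subset of $T$ contains $t_i$ for all large $i$.

Over a dense open set $T'\subset T$, the family $Y_t$ is flat with integral fibres, and the family of maps is defined at the generic point of each fibre and dominant on it. The same then holds for all its iterates. Let $g_\eta$ be the generic member. For each $n$, the equality $\deg(g_t^n)=\deg(g_\eta^n)$ holds on a dense open subset of $T$, hence at $t_i$ for all large $i$. Letting $i\to\infty$, we get
\[
\deg(g_\eta^n)\le C\lambda^n\quad\text{for all }n.
\]
For any $t\in T'$, the graph of $g_t^n$ is a component of a specialization of the graph of $g_\eta^n$. So $\deg(g_t^n)\le\deg(g_\eta^n)$ for all $n$. This is the usual semicontinuity of degrees, as in~\cite{Xie}. We take $g=g_i$ with $t_i\in T'$.

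Finally, iterating~\eqref{eq:siu} gives $\lambda^n\le d\deg(g^n)/\deg Y$, which implies the lower bound in~\eqref{eq:main}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Endomorphisms of affine varieties}

We prove a statement slightly more general than Theorem~\ref{thm:affine}.

\begin{thm}\label{thm:functions}
Suppose that $X$ is birational to a smooth quasi-projective variety $U$ with $\cO(U)\neq\C$, such that each $f^n\colon U\dto U$ is defined outside a subset of codimension $\ge2$. Then the hypothesis of Proposition~\ref{prop:criterion} holds with a constant $b$ that depends only on $d$.
\end{thm}

If $f$ is an endomorphism of an affine variety $V$, we take for $U\to V$ a projective resolution of singularities. The iterates of $f$ are defined in codimension one on $U$ by the valuative criterion of properness. So Theorem~\ref{thm:affine} follows from Theorem~\ref{thm:functions} and Proposition~\ref{prop:criterion}.

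\begin{proof}
Fix $\mu$ and a non-constant $u\in\cO(U)$. All functions $u\circ f^j$ are regular on $U$. Let $L$ be the $b$-divisor that Lemma~\ref{lem:adapted} attaches to $\om_u$. We may assume that $X$ is a smooth compactification of $U$ on which $L$ is determined, and that $\Sigma=X\setminus U$ is a simple normal crossing divisor. Then $L$ is effective and supported on $\Sigma$.

We use the following observation. Let $G$ be an effective integral divisor supported on $\Sigma$, and let $\eta$ be a $k$-canonical form with poles bounded by $k\Sigma+G$. Then
\begin{equation}\label{eq:poles}
f^{n*}\eta\ \text{ has poles on $X$ bounded by }\ k\Sigma+(f^{n*}G)_X.
\end{equation}
Indeed, $f^{n*}\eta$ is regular on $U$, because $f^n$ maps the generic point of each divisor of $U$ into $U$. Locally, $\eta$ is the quotient of a logarithmic $k$-canonical form by an equation of $G$, and the pull-back of a logarithmic form has poles of order $\le k$ along any divisor.

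The divisor $K_X+\frac12\Sigma$ is not pseudo-effective. Otherwise $K_X+\Sigma$ would be big, since $\Sigma$ is big. The spaces $H^0(X,k(K_X+\Sigma))$ are $f^*$-stable by~\eqref{eq:poles}, and this would contradict Lemma~\ref{lem:primitive}~(3).

There is thus a positive multiple $M$ of $L$ such that $K_X+\frac12\Sigma+M$ is pseudo-effective but not big. Lemma~\ref{lem:mori}~(3) gives a covering family $\Gamma$, resolved by $X$, such that $(\Sigma\cdot\Gamma)$ and $(M\cdot\Gamma)$ are bounded in terms of $d$.

Consider the integral divisor
\[
P=4K_X+2\Sigma+\lceil8M\rceil\le4(K_X+\Sigma)+\lfloor8M\rfloor.
\]
It dominates four times the big divisor $K_X+\frac12\Sigma+2M$. By Lemma~\ref{lem:round}, the system $|mP|$ defines a birational map $\phi$ for some $m=m(d)$. Let $H=\phi^*\cO(1)$.

The sections of $mP$ are $4m$-canonical forms, and their pull-backs by $f^n$ define the map $\phi\circ f^n$. By~\eqref{eq:poles},
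\[
(f^{n*}H)_X\preceq4m\,(K_X+\Sigma)+8m\,(f^{n*}M)_X.
\]
As $X$ resolves $\Gamma$ and $f^{n*}M\preceq\mu^nM$, we conclude that
\[
(f^{n*}H\cdot\Gamma)\le4m\,(\Sigma\cdot\Gamma)+8m\,\mu^n\,(M\cdot\Gamma)\le b\,\mu^n.\qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Arbitrary rational maps}

\subsection{Critical divisors}

Let $W$ be a smooth model of $X$, and view $f$ as a self-map of $W$. On a smooth model $\hat W\to W$ where $f^n$ becomes a morphism, let $\hat R_n\sim K_{\hat W}-f^{n*}K_W$ be its ramification divisor. Let $R_n$ be the trace of $\hat R_n$ on $W$. Its components are the prime divisors of $W$ along which $f^n$ is not generically \'etale, including those that $f^n$ contracts.

Let $S_n$ be the set of components of $R_1+\dots+R_n$, and $S(W)=\bigcup_nS_n$.

\begin{lem}\label{lem:critical}
If $S(W)$ is infinite, then $S_n$ has at least $n$ elements. If $S(W)$ is finite and $f$ is not pseudo-\'etale, then the conclusion of Theorem~\ref{thm:main} holds for $f$.
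\end{lem}

\begin{proof}
A prime divisor $E$ lies outside $S_{n+1}$ if and only if $E\notin S_1$ and $f(E)\notin S_n$. So $S_n=S_{n+1}$ implies $S_{n+1}=S_{n+2}$, which proves the first claim.

Suppose that $S(W)$ is finite, and let $U$ be the complement of the union of its elements. By the same remark, each iterate of $f$ is \'etale at the generic point of every prime divisor of $U$, and maps this point into $U$. As $f$ is not pseudo-\'etale, we have $\cO(U)\ne\C$, and Theorem~\ref{thm:functions} applies.
\end{proof}

\begin{lem}\label{lem:nonuniruled}
If $X$ is smooth and not uniruled, then $S(X)$ is finite.
\end{lem}

\begin{proof}
The divisor $K_X$ is pseudo-effective by~\cite{BDPP}, and so is $K_X-R_n\sim(f^{n*}K_X)_X$. The elements of $S(X)$ therefore have bounded degree.

Suppose that there are infinitely many of them. Then some $E\in S(X)$ moves in a non-constant family of divisors parametrized by a curve. For $n$ large, the map from the $n$-th symmetric power of this curve to the Picard scheme has fibres of positive dimension. So a divisor numerically equivalent to $nE$ moves in a pencil. This gives a non-constant function $u$ such that $nK_X-(u)_\infty$ is pseudo-effective.

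On a high model $\hX$ we have $f^{j*}K_X\preceq K_{\hX}$ for all $j<d$. Hence $ndK_{\hX}-\om_u$ is pseudo-effective, and $X$ is of general type by Lemma~\ref{lem:primitive}~(1). This contradicts Lemma~\ref{lem:primitive}~(3).
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:varieties}}

By Lemmas~\ref{lem:critical} and~\ref{lem:nonuniruled}, we may assume that $X$ is uniruled. Let $\lambda\le\Lambda$, and fix a rational number $\mu\in(\lambda,2\lambda)$. The constants $C$ below depend only on $d$ and $\Lambda$.

Take $L$ as in Lemma~\ref{lem:adapted}, and assume that it is determined on the smooth model $X$. Since $K_X$ is not pseudo-effective, there is a positive multiple $M$ of $L$ such that $K_X+M$ is pseudo-effective but not big. Lemma~\ref{lem:mori}~(3) gives a covering family $\Gamma_0$ with $(M\cdot\Gamma_0)\le C$. As $f^*M\preceq\mu M$, the degree of $M$ is bounded on the separating set $\{f^j\Gamma_0\}_{j<d}$. Theorem~\ref{thm:NF} now provides a bounded model $(W,H)$. This proves Theorem~\ref{thm:varieties}.

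\medskip

Suppose now that $f$ is not pseudo-\'etale. If $S(W)$ is finite for some value of $\mu$, we are done by Lemma~\ref{lem:critical}. So we assume that it is infinite, and we prove~\eqref{eq:criterion} with $b=C$.

The variety $W$ is bounded, and it is rationally connected by Lemma~\ref{lem:volume}. Every point $x\in W$ lies on a very free curve~\cite[IV.3.9]{Ko96}. Such a curve deforms with the pair $(W,x)$, so by Noetherian induction it can be chosen of degree $\le C$. Let $\Gamma_x$ be the family of its deformations. The set $\{\Gamma_x\}$ is separating, and $(M\cdot\Gamma_x)\le C$ by~\eqref{eq:siu}.

\begin{lem}\label{lem:small}
The divisor $R_n$ has degree at most $C\mu^n$. Viewed as a $b$-divisor determined on $W$, it satisfies $(R_n\cdot\Gamma)\le C\mu^n(M\cdot\Gamma)$ for every covering family $\Gamma$.
\end{lem}

\begin{proof}
By~\eqref{eq:free} and~\eqref{eq:NFcurves}, every covering family satisfies
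\begin{equation}\label{eq:small}
(\hat R_n\cdot\Gamma)\le(-K_W\cdot f^n\Gamma)\le3\mu^n(M\cdot\Gamma)\quad\text{and}\quad(K_{\hat W/W}\cdot\Gamma)\le3(M\cdot\Gamma).
\end{equation}
Since $W$ resolves $\Gamma_x$, there is a number $r=C\mu^n$ such that $(R_n\cdot\Gamma_x)\le r$ for all $x$. The members of $\Gamma_x$ through $x$ cover a dense subset of $W$, so $\mult_xR_n\le r$ for all $x$. The pair $(W,R_n/r)$ is therefore canonical~\cite[3.14.1]{Ko97}, which gives
\[
R_n\le\hat R_n+r\,K_{\hat W/W}.
\]
The second assertion now follows from~\eqref{eq:small}.

The pair $(W,R_n/2r)$ is klt, so $K_W+R_n/2r+2dH$ is nef by the cone theorem. Its degree on $\Gamma_x$ is bounded. By Lemma~\ref{lem:volume}, so is its intersection with $H^{d-1}$. This proves the first assertion.
\end{proof}

Let $\rho\le C$ be the Picard number of $W$. By Lemma~\ref{lem:critical}, the set $S_{\rho+1}$ contains distinct prime divisors $E_0,\dots,E_\rho$, and they have bounded degree by Lemma~\ref{lem:small}. Their classes satisfy a non-trivial relation $\sum a_i[E_i]=0$ in $H^2(W,\mathbb Z)$. The tuple $(W,E_0,\dots,E_\rho)$ is bounded, and these classes are locally constant along a stratification of the parameter space. So we may take $|a_i|\le C$.

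As $H^1(W,\cO_W)=0$, we have $\sum a_iE_i=\dv u$ for a non-constant function $u$. Its polar $b$-divisor satisfies $(u)_\infty\le C(R_1+\dots+R_{\rho+1})$. By Lemma~\ref{lem:small} and the inequality $f^*M\preceq\mu M$, we get
\[
(\om_u\cdot\Gamma)\le C\,(M\cdot\Gamma)\quad\text{for every covering family }\Gamma.
\]
Taking $\Gamma=\Gamma_x$ and applying Lemma~\ref{lem:volume}, we see that $(H\cdot\om_u^{d-1})\le C$. On the other hand $(\om_u^d)\ge1$ by Lemma~\ref{lem:primitive}~(1). So $C\om_u-H$ is pseudo-effective by~\eqref{eq:siu}. Finally,
\[
(f^{n*}H\cdot\Gamma_0)\le C\,(\om_u\cdot f^n\Gamma_0)\le C\,(M\cdot f^n\Gamma_0)\le C\mu^n
\]
for all $n\ge0$. This is~\eqref{eq:criterion}, and Theorem~\ref{thm:main} follows from Proposition~\ref{prop:criterion}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{thebibliography}{BCHM10}
\addcontentsline{toc}{section}{References}

\bibitem[Bir21]{Bi1} C.~Birkar. Singularities of linear systems and boundedness of Fano varieties. \emph{Ann. of Math.} 193 (2021).

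\bibitem[Bir23a]{Bi2} C.~Birkar. Geometry of polarised varieties. \emph{Publ. Math. IH\'ES} 137 (2023).

\bibitem[Bir23b]{Bi3} C.~Birkar. Singularities on Fano fibrations and beyond. arXiv:2305.18770.

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan. Existence of minimal models for varieties of log general type. \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem[BDS24]{BDS} C.~Birkar, G.~Di Cerbo and R.~Svaldi. Boundedness of elliptic Calabi--Yau varieties with a rational section. \emph{J. Differential Geom.} 128 (2024).

\bibitem[BC16]{BC} J.~Blanc and S.~Cantat. Dynamical degrees of birational transformations of projective surfaces. \emph{J. Amer. Math. Soc.} 29 (2016).

\bibitem[BDPP13]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and T.~Peternell. The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension. \emph{J. Algebraic Geom.} 22 (2013).

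\bibitem[BFJ08]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson. Degree growth of meromorphic surface maps. \emph{Duke Math. J.} 141 (2008).

\bibitem[DF21]{DF} N.-B.~Dang and C.~Favre. Spectral interpretations of dynamical degrees and applications. \emph{Ann. of Math.} 194 (2021).

\bibitem[DF01]{DiF} J.~Diller and C.~Favre. Dynamics of bimeromorphic maps of surfaces. \emph{Amer. J. Math.} 123 (2001).

\bibitem[Els95]{El} L.~Elsner. The generalized spectral-radius theorem: an analytic-geometric proof. \emph{Linear Algebra Appl.} 220 (1995).

\bibitem[FJ11]{FJ} C.~Favre and M.~Jonsson. Dynamical compactifications of $\mathbf C^2$. \emph{Ann. of Math.} 173 (2011).

\bibitem[Fil20]{Fi} S.~Filipazzi. On a generalized canonical bundle formula and generalized adjunction. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 21 (2020).

\bibitem[FM00]{FM} O.~Fujino and S.~Mori. A canonical bundle formula. \emph{J. Differential Geom.} 56 (2000).

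\bibitem[Hu26]{Hu} F.~Hu. Degree growth of rational and meromorphic self-maps. arXiv:2610.18094.

\bibitem[Kol96]{Ko96} J.~Koll\'ar. \emph{Rational curves on algebraic varieties}. Springer, 1996.

\bibitem[Kol97]{Ko97} J.~Koll\'ar. Singularities of pairs. In \emph{Algebraic geometry, Santa Cruz 1995}, Proc. Sympos. Pure Math. 62, 1997.

\bibitem[KMM92]{KMM} J.~Koll\'ar, Y.~Miyaoka and S.~Mori. Rational connectedness and boundedness of Fano manifolds. \emph{J. Differential Geom.} 36 (1992).

\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori. \emph{Birational geometry of algebraic varieties}. Cambridge University Press, 1998.

\bibitem[Laz04]{La} R.~Lazarsfeld. \emph{Positivity in algebraic geometry I, II}. Springer, 2004.

\bibitem[Sil14]{Si} J.~H.~Silverman. Dynamical degree, arithmetic entropy, and canonical heights for dominant rational self-maps of projective space. \emph{Ergodic Theory Dynam. Systems} 34 (2014).

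\bibitem[Xie15]{Xie} J.~Xie. Periodic points of birational transformations on projective surfaces. \emph{Duke Math. J.} 164 (2015).

\end{thebibliography}

\end{document}
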